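\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\cN{\mathcal{N}}
\def\cR{\mathcal{R}}
\def\lan{\langle}
\def\ran{\rangle}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Ric}{Ric}

\title[A Bonnet--Myers theorem for surfaces]{A Bonnet--Myers Theorem for Minimal Surfaces\\ and Harmonic Maps with Finite Index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Morse index and the genus of a closed orientable immersed minimal surface control its area, in any codimension, when the complex sectional curvature of the target has a positive lower bound. The estimate is linear and uses no other information on the target. For spheres it reads $\kappa\Area\le4\pi(\Ind-n+3)$, with equality for great spheres. It follows that there are no stable immersed minimal tori, and that a closed target contains a branched minimal sphere of area at most $4\pi/\kappa$. A similar estimate holds for all harmonic maps into K\"ahler manifolds of positive bisectional curvature which are neither holomorphic nor antiholomorphic. Finally, a Sacks--Uhlenbeck sequence with bounded index has bounded energy if the closed target is a three-manifold of positive Ricci curvature, or has odd dimension and positive complex sectional curvature.
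\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\Sigma$ is a closed connected Riemann surface of genus $\gamma$ with a conformal metric $g$, and $N$ is a Riemannian manifold of dimension $n$. For $u:\Sigma\to N$ and $\alpha\ge1$, the energy and the Sacks--Uhlenbeck energy \cite{SU} are
$$E(u)=\frac12\int_\Sigma|\nabla u|^2\,dV_g,\qquad
E_\alpha(u)=\frac12\int_\Sigma\big\{(1+|\nabla u|^2)^\alpha-1\big\}\,dV_g .$$
Their critical points are the harmonic and the $\alpha$-harmonic maps, and $\Ind(u)$ denotes the corresponding Morse index. A nonconstant weakly conformal harmonic map is a branched minimal immersion. It also has an index $\Ind_A(u)$ as a critical point of area. By Ejiri and Micallef \cite{EM},
\begin{equation}\label{EM}
\Ind(u)\le\Ind_A(u)\le\Ind(u)+6\gamma .
\end{equation}

A sequence of such maps with bounded energy converges, up to a subsequence, to a limit made of harmonic maps joined by geodesic necks. The necks may have infinite length and may carry energy \cite{LW,LW2}. Li, Liu and Wang \cite{LLW} proved that the necks have finite length if $N$ is closed, $\Ric_N>0$, and both the energy and the index are bounded. Their proof applies the Bonnet--Myers argument along the necks. Later work on the index under blow-up, such as \cite{DRS,Sch}, also starts from an energy bound.

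For a geodesic no such bound has to be assumed: in positive curvature, the index itself bounds the length linearly. This raises the following question. \emph{In a positively curved target, does the index of a surface bound its energy?}

When the Jacobi operator can be compared with a scalar operator, as for two-sided surfaces in three-manifolds or for maps into round spheres \cite{Ka}, one can use upper bounds for eigenvalues on surfaces. For other targets the main tool is the method of Siu--Yau \cite{SY} and Micallef--Moore \cite{MM}, which obtains negative directions from the Riemann--Roch theorem; see \cite{CW1} for a recent refinement. This count does not see the area, and it deteriorates with the genus. In genus zero, Moore and Ream \cite[Theorem 5.1]{MR} give a lower bound for the index which is linear in the energy, with an unspecified constant, for closed targets of positive half-isotropic curvature. For stable surfaces of positive genus in positive isotropic curvature, there are restrictions on coverings and on the systole, due to Fraser \cite{Fr}, Fraser--Schoen \cite{FS}, and C.~Li and Y.~Wang \cite{LiWa}. On the other hand, a lower bound for the isotropic curvature does not bound the radius of stable discs \cite{CW2}.

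In this paper we compare the Jacobi operator with the scalar Laplacian in every genus and codimension. Let $(\cdot,\cdot)$ be the complex bilinear extension of the metric of $N$, and put $\lan Z,W\ran=(Z,\bar W)$. The sign of the curvature tensor is such that $R(X,Y,X,Y)$ is the sectional curvature of an orthonormal pair. We write $K_\C\ge\kappa$ if
$$R(Z,W,\bar Z,\bar W)\ge\kappa|Z\wedge W|^2=\kappa\big(|Z|^2|W|^2-|\lan Z,W\ran|^2\big)$$
for all $Z,W\in TN\otimes\C$. On a closed manifold this holds for some $\kappa>0$ if the curvature operator is positive, or if the sectional curvature is pointwise strictly $1/4$-pinched \cite{Br}.

Let $\mu$ be a nonzero measure on $\Sigma$ with smooth density. We denote by $\cN(\mu,\lambda)$ the largest dimension of a space of smooth real functions on which
$$\int_\Sigma|\nabla f|^2dV_g-\lambda\int_\Sigma f^2d\mu$$
is negative definite. For an area measure this is the number of eigenvalues of the Laplacian below $\lambda$. Note that $\cN(\mu,\lambda)\ge1$ for $\lambda>0$. Below, $C_0$ is an absolute constant.

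\begin{thm}\label{main1}
Let $n\ge3$ and $K_\C\ge\kappa>0$. Let $u:\Sigma\to N$ be a branched minimal immersion, with area measure $dA$ and with $b$ branch points counted with multiplicity. Then
\begin{equation}\label{comp}
\Ind_A(u)\ \ge\ \cN(dA,2\kappa)-(n-3)(\gamma-1)-b .
\end{equation}
Consequently
\begin{equation}\label{area}
\kappa\Area(u)\le C_0\big(\Ind_A(u)+b+n\gamma\big),
\end{equation}
and if $\gamma=0$,
\begin{equation}\label{sphere}
\kappa\Area(u)\le4\pi\big(\Ind(u)+b-n+3\big).
\end{equation}
\end{thm}

Here $N$ need not be compact or complete, and no upper curvature bound is used. A great two-sphere in the unit sphere $S^n$ has index $n-2$ and gives equality in \eqref{comp} and \eqref{sphere}.

\begin{cor}\label{cor}
Let $N$ be closed, with $n\ge3$ and $K_\C\ge\kappa>0$.
\begin{enumerate}
\item For closed connected orientable immersed minimal surfaces in $N$, the quantities $\Area+\gamma+1$ and $\Ind_A+\gamma+1$ are comparable, with constants depending only on $N$.
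\item Every immersed minimal torus in $N$ is unstable.
\item $N$ contains a branched minimal two-sphere of area at most $4\pi/\kappa$.
\end{enumerate}
\end{cor}

Part (2) proves, for immersed tori, the conjecture of Lawson and Simons \cite{LS} that a closed simply connected strictly $1/4$-pinched manifold contains no stable minimal submanifold. Part (3) is sharp. For $n=3$, stronger results of this kind are known \cite{MN}.

For K\"ahler targets, neither conformality nor a correction for branch points is needed. Let $e'$ and $e''$ be the $\partial$- and $\bar\partial$-energy measures of $u$, so that $E(u)=e'(\Sigma)+e''(\Sigma)$, and let $c_1(u)=\int_\Sigma u^*c_1(N)$. We assume
\begin{equation}\label{bis}
R(V,\bar W,\bar V,W)\ge\frac\kappa2\big(|V|^2|W|^2+|\lan V,W\ran|^2\big),\qquad V,W\in T^{1,0}N .
\end{equation}
Equality holds when the holomorphic sectional curvature is the constant $\kappa$. A closed K\"ahler manifold of positive bisectional curvature satisfies \eqref{bis} for some $\kappa>0$.

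\begin{thm}\label{main2}
Let $N$ be a K\"ahler manifold of complex dimension $m$ satisfying \eqref{bis} with $\kappa>0$. If $u:\Sigma\to N$ is harmonic and not holomorphic, then
\begin{equation}\label{kcomp}
\Ind(u)\ge c_1(u)+m(1-\gamma)+\cN(e'',2\kappa).
\end{equation}
If $u$ is not antiholomorphic either, then
$$\kappa E(u)\le C_0\big(\Ind(u)+m\gamma\big).$$
In this case $\kappa E(u)\le8\pi(\Ind(u)-m)$ when $\gamma=0$, and $u$ is unstable when $\gamma=1$.
\end{thm}

Without its last term, \eqref{kcomp} is the classical count of \cite{SY,EW}. The energy bound is uniform in the conformal structure of $\Sigma$. It therefore removes the energy hypothesis from \cite[Theorem 1.2]{LLW} for these maps. Our last theorem does the same for \cite[Theorem 1.1]{LLW}. In dimension three it needs no additional curvature assumption.

\begin{thm}\label{main3}
Fix $(\Sigma,g)$, and let $N$ be a closed manifold such that either
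\begin{enumerate}
\item[(a)] $n=3$ and $\Ric_N>0$, or
\item[(b)] $n\ge3$ is odd and $K_\C\ge\kappa>0$.
\end{enumerate}
Let $\alpha_k\ge1$, $\alpha_k\to1$, and let $u_k:\Sigma\to N$ be smooth $\alpha_k$-harmonic maps. If $\Ind(u_k)$ is bounded, then $E_{\alpha_k}(u_k)$ is bounded.
\end{thm}

By \cite{LLW}, bounded index alone thus gives necks of finite length and the energy identity for Sacks--Uhlenbeck sequences in these targets.

\begin{rem}
Simple examples limit possible extensions. The space $\C P^2$ has $K_\C\ge0$ and positive sectional curvature, and it contains stable immersed spheres of arbitrarily large area. The product $S^1\times\R P^3$ has positive isotropic curvature, and the covers of $S^1\times\R P^1$ in the first factor are stable tori of unbounded area (compare \cite{FS}). Holomorphic maps into a factor of $S^2\times S^3$ show that $\Ric_N>0$ is not enough for Theorem \ref{main3} in higher dimensions. Finally, a long flat torus maps onto $\R P^1\subset\R P^3$ by a stable harmonic map of large energy, so the bound in Theorem \ref{main3} must depend on the conformal structure.
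\end{rem}

\begin{rem}
We do not know whether $b$ can be dropped from \eqref{area}, or whether Theorem \ref{main3}(b) holds in even dimensions $n\ge4$. The parity of $n$ is used only in the cylinder case of Proposition \ref{liou}.
\end{rem}

\section{The Proofs of Theorems \ref{main1} and \ref{main2}}

The method of \cite{SY,MM} tests the second variation on holomorphic sections. Our strategy is to enlarge this space. We allow $\bar\partial V=f\,\bar\partial u$, where $f$ is a combination of low eigenfunctions of the Laplacian. Each eigenfunction adds one to the Riemann--Roch count, and the second variation remains negative on the whole enlarged space.

\subsection{The index forms}

Let $u$ be harmonic and let $z=x+iy$ be a local holomorphic coordinate. The operator $\nabla_{\bar z}$ makes $\mathbf E=u^*TN\otimes\C$ a holomorphic bundle of degree zero. The form $(\cdot,\cdot)$ is holomorphic, and $u_z\,dz$ is a holomorphic section of $K\otimes\mathbf E$, where $K$ is the canonical bundle. Put
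$$\cR(V)=R(V,u_z,\bar V,u_{\bar z}).$$
The Hermitian extension of the second variation of energy is \cite{MM}
\begin{equation}\label{MM}
I(V)=4\int\big(|\nabla_{\bar z}V|^2-\cR(V)\big)\,dx\,dy .
\end{equation}
This also holds for compactly supported sections on an open surface. Recall that a real quadratic form and its Hermitian extension have the same index.

If $u$ is nonconstant, the zeros of $u_z$ are isolated, and $u_z$ spans a holomorphic line subbundle $L\subset\mathbf E$ which extends across them. Suppose in addition that $u$ is weakly conformal, that is, $(u_z,u_z)=0$. The energy and area densities of an arbitrary map $v$ are $2|v_z|^2$ and $2(|v_z|^4-|(v_z,v_z)|^2)^{1/2}$. Hence the second variation of area in a real direction $X$ is
$$I_A(X)=I(X)-8\int\frac{|(\nabla_zX,u_z)|^2}{|u_z|^2}\,dx\,dy$$
(see \cite{EM}). Add these identities for the real and imaginary parts of $V$. The subtracted term becomes
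$$4\int\frac{|(\nabla_zV,u_z)|^2+|\lan\nabla_{\bar z}V,u_z\ran|^2}{|u_z|^2}\,dx\,dy .$$
Its second part removes the $L$-component of $\nabla_{\bar z}V$ from \eqref{MM}. So, if $[V]$ is the image of $V$ in the bundle $\mathbf E/L$ with the quotient metric, then
\begin{equation}\label{IA}
I_A(V)\le4\int\big(|\partial_{\bar z}[V]|^2-\cR(V)\big)\,dx\,dy .
\end{equation}

\subsection{The comparison lemma}

For a holomorphic bundle $F$ over $\Sigma$, put $\chi(F)=\deg F+(1-\gamma)\operatorname{rank}F$.

\begin{lem}\label{key}
Let $F$ be a Hermitian holomorphic bundle over $\Sigma$, and let $\varphi\,dz$ be a nonzero holomorphic section of $K\otimes F^*$. Let $\cR\,dx\,dy$ be a continuous Hermitian form on $F$ with values in densities. Suppose that $\cR$ is positive definite on some nonempty open set, and that for some $\kappa>0$,
$$\cR(V)\ge\kappa|\varphi(V)|^2\qquad\text{for all }V\in F .$$
Put $\mu=2|\varphi|^2dx\,dy$. Then the form
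$$q(V)=\int_\Sigma\big(|\partial_{\bar z}V|^2-\cR(V)\big)\,dx\,dy$$
has index at least $\chi(F)+\cN(\mu,2\kappa)$ on smooth sections.
\end{lem}

\begin{proof}
On a closed surface, $4\int|f_z|^2dx\,dy=\int|\nabla f|^2dV_g$ for every complex function $f$. Hence there is a complex space $\mathcal E$ of smooth functions, of dimension $\cN(\mu,2\kappa)$, such that
\begin{equation}\label{low}
\int|f_z|^2<\kappa\int|f|^2|\varphi|^2\qquad\text{for }0\ne f\in\mathcal E .
\end{equation}
Define $\varphi^\sharp$ by $\varphi(V)=\lan V,\varphi^\sharp\ran$. Then $\varphi^\sharp d\bar z$ is a global $F$-valued $(0,1)$-form. By the Riemann--Roch theorem, the operator
$$W^{1,2}(F)\oplus\mathcal E\to L^2(\Lambda^{0,1}\otimes F),\qquad (V,f)\mapsto(\partial_{\bar z}V-f\varphi^\sharp)\,d\bar z$$
is Fredholm of index $\chi(F)+\dim\mathcal E$. Its kernel has at least this dimension and consists of smooth pairs. Since $\varphi$ has isolated zeros, $V$ determines $f$. It remains to show that $q(V)<0$ for each nonzero pair in the kernel.

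If $f=0$, then $V$ is holomorphic and has isolated zeros, so $q(V)=-\int\cR(V)<0$.

Let $f\ne0$, and put $a=\varphi(V)$. Then $a\,dz$ is a global form, and $\partial_{\bar z}a=f|\varphi|^2$ because $\varphi$ is holomorphic. By Stokes' theorem,
$$S:=\int|\partial_{\bar z}V|^2=\int|f|^2|\varphi|^2=\int\bar f\,\partial_{\bar z}a=-\int a\,\overline{f_z}.$$
We have $S>0$, so $a\not\equiv0$. The Cauchy--Schwarz inequality and \eqref{low} give $S^2<\kappa S\int|a|^2$. Therefore $S<\kappa\int|a|^2\le\int\cR(V)$.
\end{proof}

We also need two known bounds for the eigenvalues $0=\lambda_0<\lambda_1\le\cdots$ of a smooth metric on $\Sigma$. Hassannezhad \cite{Ha} proved that $\lambda_j\Area\le C(\gamma+j)$ with an absolute constant $C$. Karpukhin, Nadirashvili, Penskoi and Polterovich \cite{KNPP} proved that $\lambda_j\Area\le8\pi j$ when $\gamma=0$. Both bounds extend to a measure $\mu$ whose density has isolated zeros: replace $\mu$ by $\mu+\delta\,dV_g$ and let $\delta\to0$. For $j=\cN(\mu,2\kappa)$ we have $\lambda_j\ge2\kappa$. Thus
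\begin{equation}\label{eig}
\kappa\mu(\Sigma)\le C\big(\gamma+\cN(\mu,2\kappa)\big),\qquad
\kappa\mu(\Sigma)\le4\pi\,\cN(\mu,2\kappa)\quad\text{if }\gamma=0 .
\end{equation}

\subsection{Minimal surfaces and K\"ahler targets}

\begin{proof}[The proof of Theorem \ref{main1}]
Take $F=\mathbf E/L$ and $\varphi([V])=(V,u_z)$. This is well defined since $u$ is weakly conformal, and holomorphic since $u$ is harmonic. The vectors $u_z$ and $u_{\bar z}$ are Hermitian orthogonal, so $|\varphi|=|u_z|$ and $\mu=dA$. The form $\cR$ descends to $F$, and
$$\cR(V)\ge\kappa|V\wedge u_z|^2=\kappa|u_z|^2|[V]|^2\ge\kappa|\varphi([V])|^2 .$$
In particular $\cR$ is positive definite away from the branch points. Since $\deg L=2-2\gamma+b$,
$$\chi(F)=2\gamma-2-b+(n-1)(1-\gamma)=-(n-3)(\gamma-1)-b .$$
Lift sections of $F$ to the Hermitian complement of $L$. Then \eqref{IA} and Lemma \ref{key} give \eqref{comp}. The bounds \eqref{area} and \eqref{sphere} follow from \eqref{eig} and \eqref{EM}.
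\end{proof}

\begin{proof}[The proof of Corollary \ref{cor}]
Part (1) combines \eqref{area} with the bound $\Ind_A\le C(N)(\Area+\gamma)$ of \cite{EM}. For an immersed torus, \eqref{comp} gives $\Ind_A\ge\cN(dA,2\kappa)\ge1$, which is (2).

For (3), note that the universal cover of $N$ is compact. Hence $\pi_j(N)\ne0$ for some $2\le j\le n$. By \cite{MM}, every metric on $N$ then admits a nonconstant harmonic two-sphere of index at most $j-2\le n-2$. Such a sphere is a branched cover of a prime (not multiply covered) minimal sphere or projective plane. For a generic metric, prime minimal surfaces, orientable or not, have no branch points \cite[Theorem 5.1.1]{Mo}.

Choose generic metrics converging to the given one. They satisfy $K_\C\ge\kappa_i$ with $\kappa_i\to\kappa$. We obtain harmonic spheres $v_i\circ\rho_i$ of index at most $n-2$, where $v_i:S^2\to N$ is a minimal immersion and $\rho_i:S^2\to S^2$ is holomorphic. Pulling back by $\rho_i$ multiplies the index form by $\deg\rho_i$, so $\Ind(v_i)\le n-2$. By \eqref{sphere}, $E(v_i)\le4\pi/\kappa_i$. By the compactness theory of \cite{SU}, a subsequence either converges smoothly to a nonconstant harmonic sphere or develops a bubble. In both cases we obtain a nonconstant harmonic sphere of area at most $4\pi/\kappa$.
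\end{proof}

\begin{proof}[The proof of Theorem \ref{main2}]
Take the parallel subbundle $F=u^*T^{1,0}N$ of $\mathbf E$, for which $\chi(F)=c_1(u)+m(1-\gamma)$. Let $W$ be the $(1,0)$-part of $u_{\bar z}$. Then
$$\varphi(V)=(V,u_z)=\lan V,W\ran$$
is holomorphic on $F$, and it is nonzero because $u$ is not holomorphic. Moreover $\mu=2|W|^2dx\,dy=e''$. By the K\"ahler symmetries and \eqref{bis},
$$\cR(V)=R(V,\bar W,\bar V,W)\ge\frac\kappa2\big(|V|^2|W|^2+|\lan V,W\ran|^2\big)\ge\kappa|\varphi(V)|^2 .$$
Lemma \ref{key} and \eqref{MM} give \eqref{kcomp}.

If $u$ is not antiholomorphic, we can also apply \eqref{kcomp} with the opposite orientation of $\Sigma$. This changes the sign of $c_1(u)$ and exchanges $e'$ and $e''$. The sum of the two inequalities is
$$\cN(e',2\kappa)+\cN(e'',2\kappa)\le2\Ind(u)+2m(\gamma-1).$$
The left side is at least $2$. This and \eqref{eig} give the remaining assertions.
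\end{proof}

\section{The Proof of Theorem \ref{main3}}

In this section $N$ satisfies (a) or (b) of Theorem \ref{main3}. A map is called stable on an open set if its second variation is nonnegative on all fields with compact support in that set. We first exclude the stable maps which could arise as blow-up limits. We then study the first scale at which the energy becomes large.

\subsection{Stable maps from the plane and the cylinder}

The next proof uses H\"ormander's duality method, which Gromov \cite{Gr} applied to stable minimal discs. It ends with a parity argument in the spirit of Synge's theorem.

\begin{pro}\label{liou}
Let $u:\Omega\to N$ be a stable harmonic map with bounded gradient. Suppose that $\Omega=\C$, or that $\Omega=\C/2\pi i\mathbb Z$ and $u$ is weakly conformal. Then $u$ is constant.
\end{pro}

\begin{proof}
Otherwise we may assume $u_z(0)\ne0$. Let $D$ be a small disc about $0$. There is $c>0$ such that
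\begin{equation}\label{pos}
\cR(V)\ge c\,|V\wedge u_z|^2
\end{equation}
for all $V$ in case (b). In case (a), \eqref{pos} holds whenever $V$ and $u_z$ lie in a complex plane on which $(\cdot,\cdot)$ is degenerate. Indeed, such a plane is spanned by $e_1+ie_2$ and $e_3$ for an orthonormal frame, and its complex sectional curvature is $\frac12\Ric(e_3,e_3)$.

\smallskip
\emph{Step 1: sections with a pole.} Let $F\subset\mathbf E$ be a holomorphic subbundle on which \eqref{pos} holds. Let $\xi\in F_0^*$ vanish on $F_0\cap\C u_z(0)$. We claim that $F^*$ has a meromorphic section $\sigma$ which is holomorphic away from $0$, has principal part $\xi/z$ there, and lies in $L^2(\Omega\setminus D)$.

Let $V\in C_c^\infty(F)$. By stability, \eqref{MM} and \eqref{pos},
$$\|V\wedge u_z\|_{L^2}\le C\|\nabla_{\bar z}V\|_{L^2}.$$
Also $\nabla_{\bar z}(V\wedge u_z)=\nabla_{\bar z}V\wedge u_z$. The interior estimate for $\bar\partial$ on $D$ gives
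$$|\xi(V(0))|\le C|V\wedge u_z|(0)\le C\big(\|\nabla_{\bar z}V\|_{L^4(D)}+\|\nabla_{\bar z}V\|_{L^2(\Omega\setminus D)}\big).$$
By the Hahn--Banach theorem there is a section $\sigma$, of class $L^{4/3}$ on $D$ and $L^2$ outside $D$, with $\int\sigma(\nabla_{\bar z}V)=-\pi\,\xi(V(0))$ for all $V$. Thus $\partial_{\bar z}\sigma=\pi\xi\delta_0$, which proves the claim.

\smallskip
\emph{Step 2: the conformal case.} Let $F$ be the annihilator of $L$ for $(\cdot,\cdot)$. Then \eqref{pos} holds on $F$. Also $F=L\oplus\nu_\C$ orthogonally, where $\nu$ is the real normal bundle, extended across the branch points. Let $\xi_1,\dots,\xi_{n-2}$ be an orthonormal basis of $\nu$ at $0$, and let $\sigma_j$ be the section given by Step 1 for the functional $(\xi_j,\cdot)$.

The function $\sigma_j(u_z)$ has no pole and is square integrable, so it vanishes. Hence $\sigma_j$ is a section of $(F/L)^*$. The form $(\cdot,\cdot)$ identifies this bundle holomorphically and isometrically with $F/L=\nu_\C$. The functions
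$$H_{jl}=(\sigma_j,\sigma_l)=\delta_{jl}z^{-2}+O(|z|^{-1})$$
are therefore holomorphic away from $0$ and integrable outside $D$.

On $\C$ this is impossible. The function $z^2H_{11}$ is entire and equals $1$ at $0$, so the mean of $|H_{11}|$ over $|z|=r$ is at least $r^{-2}$.

On the cylinder, $H_{jl}$ tends to zero at both ends. As a function of $\zeta=e^z$ it is rational, vanishes at $0$ and $\infty$, and has at most a double pole at $1$. So $H_{jl}=\delta_{jl}\,\zeta/(\zeta-1)^2$, and
\begin{equation}\label{det}
\det(H_{jl})=\zeta^{\,n-2}(\zeta-1)^{-2(n-2)} .
\end{equation}
Now $N$ is orientable. In case (b) this is Synge's theorem. In case (a) it follows from $b_1(N)=0$, since a closed nonorientable three-manifold has $b_1>0$. Hence $\nu$ is orientable, and its unit volume element $\omega$ is parallel, thus holomorphic. Write $\sigma_1\wedge\dots\wedge\sigma_{n-2}=s\,\omega$. Then $s$ is meromorphic on $\C\setminus\{0\}$ as a function of $\zeta$, and $s^2=\det(H_{jl})$. This contradicts \eqref{det}, because $n$ is odd.

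\smallskip
\emph{Step 3: the nonconformal case.} Here $\Omega=\C$. The function $(u_z,u_z)$ is bounded and entire, hence a nonzero constant. As in Step 2, it suffices to find a function $H$ with a double pole at $0$ which is holomorphic elsewhere and integrable outside $D$.

In case (b), apply Step 1 with $F=\mathbf E\cong\mathbf E^*$ and with a vector $\xi$ such that $(\xi,u_z(0))=0$ and $(\xi,\xi)\neq0$. Take $H=(\sigma,\sigma)$.

In case (a), the annihilator of $u_z$ is a nondegenerate bundle of rank two over $\C$. It splits into two holomorphic isotropic line bundles $L_\pm$, and \eqref{pos} holds on each. Step 1 gives sections $\sigma_\pm$ of $L_\pm^*$ with simple poles at $0$. Put
$$H=\frac{\sigma_+(s_+)\,\sigma_-(s_-)}{(s_+,s_-)},$$
where $s_\pm$ are any local generators of $L_\pm$. The vector $u_z$ stays in a compact set of nonisotropic vectors, so $|(s_+,s_-)|\ge c|s_+||s_-|$. Thus $|H|\le C|\sigma_+||\sigma_-|$, as required.
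\end{proof}

\subsection{The gradient estimate}

From now on $u=u_k$, $\alpha=\alpha_k$, $\Ind(u)\le m_0$, and $k$ is large. Constants may depend on $\Sigma$, $g$, $N$ and $m_0$, but not on $k$. Put $W=(1+|\nabla u|^2)^{\alpha-1}$. The second variation of $E_\alpha$ is
$$\alpha\int W\Big(|\nabla V|^2-\sum_jR(V,u_j,V,u_j)\Big)+2\alpha(\alpha-1)\int W\frac{\lan\nabla u,\nabla V\ran^2}{1+|\nabla u|^2},$$
where $u_1,u_2$ are the derivatives of $u$ in an orthonormal frame. So on a set where $u$ is stable,
\begin{equation}\label{stab}
\int W\sum_jR(V,u_j,V,u_j)\le(2\alpha-1)\int W|\nabla V|^2 .
\end{equation}

\begin{lem}\label{conv}
Let $v_k$ be the expression of $u_k$ in a conformal coordinate $\zeta$, which may depend on $k$, and write $g=\lambda_k^2|d\zeta|^2$. Suppose that $\lambda_k$, $|\nabla\log\lambda_k|$ and $|\nabla v_k|$ are uniformly bounded on a domain containing $0$. Then a subsequence of $v_k$ converges in $C^1_{loc}$ to a harmonic map $v$. If the maps $u_k$ are stable on the domain, so is $v$.
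\end{lem}

\begin{proof}
Embed $N$ isometrically in a Euclidean space. The tension field of $v_k$ is
$$-(\alpha_k-1)\nabla\log(1+\lambda_k^{-2}|\nabla v_k|^2)\cdot\nabla v_k ,$$
which is bounded by $C(\alpha_k-1)(|\nabla^2v_k|+1)$. As in \cite{SU}, the interior $L^4$ estimate for the Laplacian absorbs the second derivatives when $\alpha_k$ is near $1$. This gives local $W^{2,4}$ bounds and the first assertion. The normalized weight
$$\lambda_k(0)^{2\alpha_k-2}W=(\lambda_k(0)/\lambda_k)^{2\alpha_k-2}(\lambda_k^2+|\nabla v_k|^2)^{\alpha_k-1}$$
is locally at most $1+o(1)$, and it tends to $1$ wherever $\nabla v\ne0$. Project a test field along $v$ to a field along $v_k$ and pass to the limit in \eqref{stab}.
\end{proof}

Fix a small $r_0>0$. About each point we use a coordinate $z$, defined for $|z|<10r_0$, in which $g=e^{2\psi}|dz|^2$ with $\frac12\le e^\psi\le2$, $|\nabla\psi|\le C$ and $|z||\nabla\psi|\le\frac12$. We write $D_r$ for coordinate discs and $B_r$ for geodesic balls. The next lemma uses the stability radius, a familiar device for minimal hypersurfaces of bounded index (see \cite{So}).

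\begin{lem}\label{grad}
For each large $k$ there is a set $P\subset\Sigma$ of at most $m_0$ points such that
$$|\nabla u(x)|\le C\big(1+d(x,P)^{-1}\big).$$
\end{lem}

\begin{proof}
Let $\rho(x)$ be the supremum of the radii $r\le r_0$ for which $u$ is stable on $B_r(x)$. For fixed $k$ it has a positive lower bound. We claim that $\rho(x)|\nabla u(x)|\le C$. If not, choose balls on which this quantity tends to infinity, and rescale at a maximum point of $(\rho(x)-d(x,\cdot))|\nabla u|$. Lemma \ref{conv} gives a nonconstant stable harmonic map from $\C$ with bounded gradient, contrary to Proposition \ref{liou}.

The balls $B_{2\rho(x)}(x)$ with $\rho(x)<r_0$ are unstable. Select disjoint ones successively, each time taking an available ball whose radius is at most twice the infimum of the available radii. The process stops after at most $m_0$ steps. Let $P$ be the set of selected centers. Each ball of the family meets a selected ball of at most twice its radius. Hence $d(x,P)\le6\rho(x)$ whenever $\rho(x)<r_0$.
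\end{proof}

\subsection{The necks}

Suppose that Theorem \ref{main3} fails, so that $E_{\alpha_k}(u_k)\to\infty$ along a subsequence. Define
$$\Theta(x,r)=r^{2\alpha-2}\int_{B_r(x)}(1+|\nabla u|^2)^\alpha\,dV_g .$$
Then $\max_x\Theta(x,r_0)\to\infty$. Choose $\Lambda=\Lambda_k\le\max_x\Theta(x,r_0)$ with
$$\Lambda\to\infty,\qquad(\alpha-1)\Lambda\to0 .$$
Let $\tau=\tau_k\le r_0$ be the radius for which $\max_x\Theta(x,\tau)=\Lambda$, and put
$$M=\max\{\|\nabla u\|_{L^\infty(\Sigma)},\,1/\tau\},\qquad J=[-\log M,\ \log2\tau].$$

Fix any center $y\in\Sigma$. Write $z=re^{i\theta}$, $r=e^t$ and $v(t,\theta)=u(z)$. Derivatives of $v$ are measured in the flat metric of the cylinder. The Pohozaev identities for the fields $r\partial_r$ and $\partial_\theta$ are
\begin{align*}
\int_{S^1}W\big((2\alpha-1)|v_t|^2-|v_\theta|^2-r^2e^{2\psi}\big)d\theta
&=2\int_{D_r}W\big((\alpha-1)|\nabla u|^2-1\big)(1+|z|\partial_r\psi)\,dV_g,\\
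\alpha\int_{S^1}W\lan v_t,v_\theta\ran\,d\theta
&=\int_{D_r}W\big((\alpha-1)|\nabla u|^2-1\big)\,\partial_\theta\psi\,dV_g .
\end{align*}
For $r\le2\tau$, a covering argument gives $r^{2\alpha-2}\int_{D_r}(1+|\nabla u|^2)^\alpha\le C\Lambda$. H\"older's inequality then gives
$$r^{2\alpha-2}\int_{D_r}W\le Cr^2\Lambda^{(\alpha-1)/\alpha}\le Cr^2 .$$
Put $w=r^{2\alpha-2}W=(r^2+e^{-2\psi}|\nabla v|^2)^{\alpha-1}$. On a circle where $|\nabla v|\le C$ we have $w\le C$, and the identities imply
\begin{equation}\label{hopf}
\Big|\int_{S^1}w\big((2\alpha-1)|v_t|^2-|v_\theta|^2\big)\Big|+\Big|\int_{S^1}w\lan v_t,v_\theta\ran\Big|\le C\big((\alpha-1)\Lambda+r^2\big),
\end{equation}
\begin{equation}\label{force}
\int_{S^1}w|\nabla v|^2\,d\theta\ge c(\alpha-1)\,r^{2\alpha-2}\int_{D_r}W|\nabla u|^2\,dV_g-Cr^2 .
\end{equation}

\begin{lem}\label{neck}
For large $k$ and any center $y$, the interval $J$ contains at most $C$ disjoint open intervals, whose complement in $J$ has length at most $C$, with the following properties. Over each of them $|\nabla v|\le1$, and
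\begin{equation}\label{scalar}
\int f^2W|\nabla v|^2\,dt\,d\theta\le C\int (f')^2W\,dt\,d\theta
\end{equation}
for every Lipschitz function $f(t)$ on the interval which vanishes at its ends.
\end{lem}

\begin{proof}
Remove from $J$ the points within distance $2$ of $\log|z(p)|$, for each $p\in P\setminus\{y\}$ in the chart. At most $m_0+1$ intervals remain, and over them $|\nabla v|\le C$ by Lemma \ref{grad}. Divide each, from left to right, into maximal intervals over which $u$ is stable. The map is unstable over any two consecutive pieces taken together. So each interval has at most $2m_0+2$ pieces.

Fix a small $\varepsilon>0$. We claim that there is $T$ such that, for large $k$, $|\nabla v|\le\varepsilon$ at distance at least $T$ from the ends of a piece. If not, translate in $t$ and apply Lemma \ref{conv}. The limit is a nonconstant stable harmonic map on the whole cylinder with bounded gradient. Its Hopf differential is bounded and holomorphic, hence constant. Along this sequence $r\to0$, so the constant is zero by \eqref{hopf}. This contradicts Proposition \ref{liou}. We shorten each piece by $T$ at both ends, and discard those of length at most $2T$.

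It remains to prove \eqref{scalar} on the resulting intervals. Let $\ell(t)\le2\pi\varepsilon$ be the length of the loop $v(t,\cdot)$. Take a parallel orthonormal frame along $t\mapsto v(t,0)$, and transport it to $v(t,\theta)$ along the short geodesic from $v(t,0)$. This gives a frame $e_1,\dots,e_n$ along $v$ with $|\nabla e_j|\le C\varepsilon\,\ell(t)$. Insert $V=fe_j$ in \eqref{stab} and sum over $j$. Since $\Ric_N>0$,
$$\int f^2W|\nabla v|^2\le C\int(f')^2W+C\varepsilon^2\int f^2W\ell^2 .$$
On each circle, $W$ is uniformly comparable to $(1+r^{-2}|\nabla v|^2)^{\alpha-1}$, a nondecreasing function of $|\nabla v|^2$. Chebyshev's integral inequality therefore gives
$$\ell^2\int_{S^1}W\le2\pi\int_{S^1}|\nabla v|^2\int_{S^1}W\le C\int_{S^1}W|\nabla v|^2 .$$
The last two constants $C$ do not depend on $\varepsilon$. For small $\varepsilon$ the error term is absorbed.
\end{proof}

We call the intervals of Lemma \ref{neck} the neck intervals.

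\begin{lem}\label{weight}
We have $\tau^{2\alpha-2}W\le C$ on $\Sigma$.
\end{lem}

\begin{proof}
It suffices to bound $(\tau M)^{\alpha-1}$. We may assume $\alpha>1$ and $M>1/\tau$. Take the center $y$ at a maximum point of $|\nabla u|$. Lemma \ref{conv} at scale $1/M$ gives
$$\int_{D_{1/M}}W|\nabla u|^2\,dV_g\ge cM^{2\alpha-2}.$$
By \eqref{force}, there is $c_1>0$ such that $\int_{S^1}w|\nabla v|^2\ge c(\alpha-1)$ for every $t$ in a neck interval with $e^{2t}\le c_1(\alpha-1)$.

Consider an interval of such values $t$, of length $l\le(\alpha-1)^{-1}$. On it $W/w=r^{2-2\alpha}$ varies by a bounded factor, and $w\le C$. With $f$ the first Dirichlet eigenfunction of the interval, \eqref{scalar} gives $(\alpha-1)l\le C/l$. So for large $k$ every interval of such values has length at most $C(\alpha-1)^{-1/2}$. The values $t\in J$ with $e^{2t}>c_1(\alpha-1)$ fill a length of at most $C+|\log(\alpha-1)|$. Hence
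$$\log(2\tau M)=|J|\le C(\alpha-1)^{-1/2},$$
and $(\tau M)^{\alpha-1}\to1$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{main3}]
Choose $x$ with $\Theta(x,\tau)=\Lambda$. By Lemma \ref{weight},
$$\Lambda\le C+\int_{B_\tau(x)}\tau^{2\alpha-2}W|\nabla u|^2\,dV_g ,$$
and the factor $\tau^{2\alpha-2}W$ is bounded. On the part of $B_\tau(x)$ where $d(\cdot,P)\ge\tau$, Lemma \ref{grad} gives $|\nabla u|\le C/\tau$. This part contributes at most $C$. The rest is covered by the sets
$$\Omega_p=\{d(\cdot,P)=d(\cdot,p)<\tau\},\qquad p\in P .$$

Use the center $y=p$. Then $\Omega_p\subset D_{2\tau}$, and $|\nabla u|\le\min\{M,C/|z|\}$ on $\Omega_p$. So the part of $\Omega_p$ in $D_{1/M}$ contributes at most $C$. The same is true of the part lying over any subset of $J$ of bounded length. This covers the complement of the neck intervals and the points within distance $1$ of their ends. On each neck interval, apply \eqref{scalar} with $f$ equal to the minimum of $1$ and the distance to the ends. By Lemma \ref{weight}, the remaining part of that interval also contributes at most $C$.

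The numbers of points $p$ and of neck intervals are bounded. Thus $\Lambda\le C$, which contradicts $\Lambda\to\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Br} S. Brendle, \emph{Ricci Flow and the Sphere Theorem}, Grad. Stud. Math. 111, Amer. Math. Soc., 2010.

\bibitem{CW1} T.-K. A. Chow and Y. Wang, Minimal two-spheres and manifolds with positive isotropic curvature, arXiv:2609.06910.

\bibitem{CW2} T.-K. A. Chow and Y. Wang, Rigidity and flexibility under positive isotropic curvature, arXiv:2609.11702.

\bibitem{DRS} F. Da Lio, T. Rivi\`ere and D. Schlagenhauf, Improved Morse index stability for sequences of harmonic maps from degenerating Riemann surfaces, arXiv:2604.17495.

\bibitem{EW} J. Eells and J. C. Wood, Harmonic maps from surfaces to complex projective spaces, \emph{Adv. Math.} 49 (1983).

\bibitem{EM} N. Ejiri and M. Micallef, Comparison between second variation of area and second variation of energy of a minimal surface, \emph{Adv. Calc. Var.} 1 (2008).

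\bibitem{Fr} A. Fraser, Fundamental groups of manifolds with positive isotropic curvature, \emph{Ann. of Math.} 158 (2003).

\bibitem{FS} A. Fraser and R. Schoen, Stability and largeness for minimal tori in higher codimension, arXiv preprint, 2023.

\bibitem{Gr} M. Gromov, Positive curvature, macroscopic dimension, spectral gaps and higher signatures, in \emph{Functional Analysis on the Eve of the 21st Century}, Vol. II, Birkh\"auser, 1996.

\bibitem{Ha} A. Hassannezhad, Conformal upper bounds for the eigenvalues of the Laplacian and Steklov problem, \emph{J. Funct. Anal.} 261 (2011).

\bibitem{Ka} M. Karpukhin, Index of minimal spheres and isoperimetric eigenvalue inequalities, \emph{Invent. Math.} 223 (2021).

\bibitem{KNPP} M. Karpukhin, N. Nadirashvili, A. Penskoi and I. Polterovich, An isoperimetric inequality for Laplace eigenvalues on the sphere, \emph{J. Differential Geom.} 118 (2021).

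\bibitem{LS} H. B. Lawson and J. Simons, On stable currents and their application to global problems in real and complex geometry, \emph{Ann. of Math.} 98 (1973).

\bibitem{LiWa} C. Li and Y. Wang, Holomorphicity and sharp systolic estimates for stable minimal surfaces, arXiv:2611.41897.

\bibitem{LLW} Y. Li, L. Liu and Y. Wang, Blowup behavior of harmonic maps with finite index, \emph{Calc. Var. Partial Differential Equations} 56 (2017).

\bibitem{LW} Y. Li and Y. Wang, A weak energy identity and the length of necks for a sequence of Sacks--Uhlenbeck $\alpha$-harmonic maps, \emph{Adv. Math.} 225 (2010).

\bibitem{LW2} Y. Li and Y. Wang, A counterexample to the energy identity for sequences of $\alpha$-harmonic maps, \emph{Pacific J. Math.} 274 (2015).

\bibitem{MN} F. C. Marques and A. Neves, Rigidity of min-max minimal spheres in three-manifolds, \emph{Duke Math. J.} 161 (2012).

\bibitem{MM} M. Micallef and J. D. Moore, Minimal two-spheres and the topology of manifolds with positive curvature on totally isotropic two-planes, \emph{Ann. of Math.} 127 (1988).

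\bibitem{Mo} J. D. Moore, \emph{Introduction to Global Analysis: Minimal Surfaces in Riemannian Manifolds}, Grad. Stud. Math. 187, Amer. Math. Soc., 2017.

\bibitem{MR} J. D. Moore and R. Ream, Minimal two-spheres of low index in manifolds of positive complex sectional curvature, arXiv:1409.3872.

\bibitem{SU} J. Sacks and K. Uhlenbeck, The existence of minimal immersions of 2-spheres, \emph{Ann. of Math.} 113 (1981).

\bibitem{Sch} D. Schlagenhauf, Stability of the Morse index for the $p$-harmonic approximation of harmonic maps into homogeneous spaces, arXiv:2506.10761.

\bibitem{SY} Y.-T. Siu and S.-T. Yau, Compact K\"ahler manifolds of positive bisectional curvature, \emph{Invent. Math.} 59 (1980).

\bibitem{So} A. Song, Morse index, Betti numbers, and singular set of bounded area minimal hypersurfaces, \emph{Duke Math. J.} 172 (2023).

\end{thebibliography}

\end{document}
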